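\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{remark}[thm]{Remark}

\newcommand{\M}{\mathcal M}
\newcommand{\Hh}{\mathcal H}
\newcommand{\Ll}{\mathcal L}
\newcommand{\Aa}{\mathcal A}
\newcommand{\F}{\mathcal F}
\newcommand{\J}{\mathcal J}
\newcommand{\T}{\mathcal T}
\newcommand{\Y}{\mathcal Y}
\newcommand{\Oo}{\mathcal O}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\Aff}{\mathbb A}
\newcommand{\Pro}{\mathbb P}
\newcommand{\G}{\mathbb G}
\newcommand{\Laz}{\mathbb L}
\newcommand{\CP}{\mathbb{CP}^\infty}
\newcommand{\Ot}{\widetilde\Omega}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tor}{Tor}
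\DeclareMathOperator{\ev}{ev}

\begin{document}

\title[The stable integral Chow ring]{The stable integral Chow ring of the moduli spaces of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a presentation of the inverse limit, under genus stabilization, of the integral Chow rings of the moduli spaces of smooth complex curves. The generators are unstable operations applied to the algebraic cobordism class of the universal curve. All relations come from the fact that the tangent bundle of a curve has rank one. As a consequence we determine which integral cohomology classes of $\M_g$ of a given degree are algebraic when $g$ is large.
\end{abstract}

\maketitle

\section{Introduction}

Our goal is to compute the part of the integral Chow ring of $\M_g$ which does not depend on the genus. This is a form, for cycles with integer coefficients, of the question raised by Mumford in \cite{Mum}.

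Let $\M_g^1$ be the smooth quasi-projective variety of triples $(C,p,v)$, where $C$ is a smooth projective curve of genus $g\geq 2$ and $v$ is a nonzero tangent vector at $p\in C$. Attaching a fixed curve of genus one at $p$ sends $\M_g^1$ to the boundary of $\M_{g+1}^1$, and $v$ trivializes the normal bundle. Cycles can therefore be specialized (Section~\ref{sec.tails}), which gives ring homomorphisms
\begin{equation}\label{eq.tower}
\cdots\xrightarrow{\ s\ } A^*(\M_{g+1}^1)\xrightarrow{\ s\ }A^*(\M_g^1)\xrightarrow{\ s\ }\cdots .
\end{equation}
We call $A^*(\M_\infty)=\bigoplus_k\varprojlim_g A^k(\M_g^1)$ the \emph{stable integral Chow ring}.

In cohomology the maps \eqref{eq.tower} are Harer's stabilization maps. For $g\geq 3k+1$ the groups $H^{2k}(\M_g,\Z)$ and $H^{2k}(\M_g^1,\Z)$ both equal $H^{2k}(B\Gamma_\infty,\Z)$, where $\Gamma_\infty$ is the stable mapping class group \cite{Har,Bol}. Madsen and Weiss \cite{MW} identified the stable cohomology with that of an infinite loop space. Rationally it is $\Q[\kappa_1,\kappa_2,\ldots]$, but integrally it is far larger than the ring generated by the $\kappa$-classes \cite{Gal,GMT}.

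The integral Chow ring of $\M_g$ has been computed for $g=2$ by Vistoli \cite{Vis} and for $g=3$ by Bishop \cite{Bis}. In arbitrary genus there are presentations for hyperelliptic curves \cite{EF,DL} and, by Edidin and Hu \cite{EH}, for hyperelliptic curves with marked Weierstrass points. These computations start from a description of the stack, or of its strata, as a quotient of a space of forms. No such description exists once $\M_g$ is of general type. To our knowledge, the only case of our problem which had been settled is codimension one \cite{AC}.

Several ideas in the proof come from earlier work. Totaro \cite{Tot1,Tot2} introduced the comparison of Chow rings with $MU^*\otimes_{MU^*}\Z$. Kazarian \cite{Kaz} and Ohmoto \cite{Ohm} treat multisingularity loci as cobordism operations, the latter by means of Vishik's work. Bianchi \cite{Bia} and Das--Petersen \cite{DP} approach the stable cohomology through branched covers of the line. Our topological calculation is modeled on Kashiwabara's calculation for $QS^{2m}$ \cite{Kas2}.

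\subsection{Statement of results}\hspace*{\fill}

{\noindent\bf Conventions and notation.} We work over $\C$, and smooth varieties are quasi-projective. Chow groups of stacks are those of \cite{EG,Kre}. We write $\Omega^*$ for algebraic cobordism and $\Laz$ for its coefficient ring, so that $A^*=\Omega^*\otimes_\Laz\Z$ \cite{LM}. The subgroup $\Ot^j(S)\subset\Omega^j(S)$ consists of the classes which vanish at every closed point.

Two known computations will serve as checks on ours.

\begin{thm}\label{thm.known}
Let $\Hh_{g,w}$ be the stack of smooth hyperelliptic curves with a marked Weierstrass point.
\begin{itemize}
\item (Vistoli \cite{Vis}) $A^*(\M_2)=\Z[\lambda_1,\lambda_2]/(10\lambda_1,\,2\lambda_1^2-24\lambda_2)$.
\item (Edidin--Hu \cite{EH}) $A^*(\Hh_{g,w})=\Z[\psi]/(4g(2g+1)\psi)$.
\end{itemize}
\end{thm}

For a partition $\omega=(\omega_1\geq\omega_2\geq\cdots)$, let $t_\omega\colon\Omega^j\to\Omega^{j+|\omega|}$ be the Landweber--Novikov operation
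\[
t_\omega[f\colon Y\to S]=f_*\bigl(c_{\omega_1}(T_f)c_{\omega_2}(T_f)\cdots\bigr),\qquad T_f=T_Y-f^*T_S .
\]
Let $m_\omega$ be its composite with $\Omega^*\to A^*$. Let $\Theta_j^k$ be the group of all natural transformations $\Ot^j\to A^k$, additive or not.

The graded ring $\Theta_j^*$ has an elementary description (Proposition~\ref{prop.operations}). It consists of those elements of $\Q[m_\omega:|\omega|+j>0]$ which take integral values on products of projective spaces. It is a polynomial ring over $\Z$, with one generator of degree $k>0$ for each partition of $k-j$. Define
\begin{equation}\label{eq.R}
R^*=\Theta^*_{-1}/I,\qquad I=\bigl(\theta\circ t_\omega\ :\ \omega_1\geq 2,\ \ \theta\in\Theta^{>0}_{|\omega|-1}\bigr).
\end{equation}

A family of smooth curves $C\to S$ of genus $g$ has a class
\[
\xi(C)=[C/S]-(1-g)[\Pro^1]\in\Ot^{-1}(S).
\]
Its relative tangent bundle is a line bundle, so $t_\omega\xi(C)=0$ when $\omega_1\geq2$. Thus $\theta\mapsto\theta(\xi(C))$ defines ring homomorphisms $R^*\to A^*(\M_g)$ and $\rho_g\colon R^*\to A^*(\M_g^1)$.

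\begin{thm}\label{thm.main}
The maps $\rho_g$ induce an isomorphism
\[
A^*(\M_\infty)\cong R^*=\Theta^*_{-1}/I .
\]
For each $k$, the map $\rho_g$ is injective on $R^k$ when $g$ is large.
\end{thm}

The statement about generators holds in all codimensions at once, with an explicit bound.

\begin{thm}\label{thm.generators}
If $g\geq2$ and $G\geq 20g^4$, then the image of $s^{G-g}\colon A^*(\M_G^1)\to A^*(\M_g^1)$ is $\rho_g(R^*)$.
\end{thm}

For the unpointed stacks we obtain the following.

\begin{thm}\label{thm.Mg}
Fix $k\geq1$.
\begin{itemize}
\item For $g\geq 20(3k+1)^4$, the groups $A^k(\M_g)$, $R^k$ and $MU^{2k}(B\Gamma_\infty)$ have the same image in $H^{2k}(\M_g,\Z)$.
\item For all large $g$, the group $R^k$ is a direct summand of $A^k(\M_g)$, with a complement consisting of homologically trivial classes.
\end{itemize}
\end{thm}

We do not prove that this complement vanishes, nor that the maps $s$ are eventually bijective. The bound on $g$ in the second statement is not effective.

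\begin{thm}\label{thm.low}
The group $R^k$ is finitely generated, and after inverting $(k+2)!$ it is free on the monomials in the $\kappa$-classes. Moreover
\[
R^1=\Z\lambda_1,\qquad
R^2=\frac{\Z\lambda_1^2\oplus\Z\lambda_2\oplus\Z\,\frac{\kappa_2}{2}}{\bigl(12\lambda_1^2-24\lambda_2\bigr)}\cong\Z^2\oplus\Z/12 .
\]
\end{thm}

\section{Description of the operations and of the stabilization maps}

\subsection{The rings $\Theta_j^*$}
Let $W_j$ be the base component of $\Omega^\infty\Sigma^{2j}MU$. Its integral homology and cohomology are polynomial rings of finite type on even generators \cite{Wil}. By the description of the Hopf ring in \cite{RW}, its homology is spanned by the images of the homology of products of projective spaces.

Vishik \cite[Theorem 5.1]{Vish} proves the following. Consider a transformation $\Omega^j\to\Omega^k$, defined on the powers of $\Pro^\infty$ and sending $0$ to $0$. If it commutes with pullback along permutations, projections, diagonals, Segre maps and inclusions of a point, then it extends to all smooth varieties. His uniqueness statement does not cover the target $MU^*$, so we include a version of his argument.

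\begin{lemma}\label{lem.unique}
Let $h^*(S)$ be $A^*(S)$ or $MU^*(S(\C))$. A natural transformation $\theta\colon\Omega^j\to h^*$ which vanishes on products of projective spaces is zero.
\end{lemma}

\begin{proof}
Let $P$ be a product of projective spaces, let $S_1,\ldots,S_r$ be smooth of dimension at most $m$, and let $x_i\in\Omega^j(P\times S_i)$. We show by induction on $m$ that $\theta(\sum x_i)=0$ on $P\times\prod S_i$. The case $m=0$ is the hypothesis.

Over a dense open subset of $S_i$, the class $x_i$ is pulled back from $P$ \cite[Section 4.4]{LM}. Pullback along a projective birational map is injective on $h^*$, because the pushforward of $1$ is a unit. So we may assume that the complement of the open subset is a union of smooth divisors. Then $x_i$ is a class from $P$ plus a sum of pushforwards from these divisors. Giving each summand its own copy of $S_i$, we reduce to the case where each $x_i$ either comes from $P$ or equals $\iota_*y$ for a single smooth divisor $\iota\colon D\to S_i$.

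Consider a summand $\iota_*y$. Let $T$ be the product of $P$ and the other factors, and let $z\in\Omega^j(T)$ be the sum of the other summands. Let $\iota_0\colon D\to\overline N$ be the zero section of the projective completion of the normal bundle. We claim that $\theta(z+\iota_{0*}y)=0$ implies $\theta(z+\iota_*y)=0$.

Restricting to a point off the zero section gives $\theta(z)=0$. Let $\tilde\iota$ be the inclusion of $D\times\Aff^1$ in the blowup of $S_i\times\Aff^1$ along $D\times0$. The class $\theta(z+\tilde\iota_*y)$ vanishes away from $T\times D\times\Aff^1$, so it equals $\tilde\iota_*w$ with $w\in h^*(T\times D)$. Restriction to $\overline N$ gives $\iota_{0*}w=0$, hence $w=0$. Restriction to the fiber over $1$ proves the claim.

Finally, $\iota_{0*}y$ is the product of $y$ and the first Chern class of a line bundle. It is therefore pulled back from $y\,c_1(\Oo(1,-1))$ on $P\times\Pro^a\times\Pro^b\times D$ for some $a,b$. Treating the summands one at a time, we reach the case $m-1$.
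\end{proof}

The next statement is the algebraic counterpart of a theorem of Kashiwabara \cite{Kas1}.

\begin{prop}\label{prop.operations}
Every class in $\widetilde{MU}{}^{2k}(W_j)$ defines an operation $\Ot^j\to\Omega^k$ which is compatible with topological realization. Reduction to Chow groups gives a ring isomorphism $H^{2*}(W_j,\Z)\cong\Theta_j^*$. This ring consists of the elements of $\Q[m_\omega:|\omega|+j>0]$ which are integral on products of projective spaces.
\end{prop}

\begin{proof}
The theories $\Omega^*$ and $MU^{2*}$ agree on products of projective spaces. So the first statement follows from Vishik's theorem and Lemma~\ref{lem.unique}. Every cohomology class of $W_j$ lifts to $MU^*(W_j)$, and the lemma gives a ring homomorphism $H^{2*}(W_j,\Z)\to\Theta_j^*$. The $m_\omega$ evaluate on $\pi_*W_j$ as the Chern numbers, so they are polynomial generators of $H^*(W_j,\Q)$. Products of projective spaces span $H_*(W_j,\Z)$. It therefore suffices to show that each $\theta\in\Theta_j^k$ agrees on them with a rational cohomology class.

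Let $v_i\in\pi_{2k_i}W_j\subset\Laz$ with $k_i>0$, and let $e_i$ be the class of a point of $(\Pro^1)^{k_i}$. When $\sum k_i=k$, let $\Phi(v_1,\ldots,v_r)$ be the degree of $\theta(\sum v_ie_i)$ on $\prod_i(\Pro^1)^{k_i}$. Fixing any one coordinate in the $i$-th block kills $v_ie_i$. Hence, for arbitrary $k_i$,
\[
\theta\Bigl(\sum v_ie_i\Bigr)=\sum_{B\,:\,\sum_{i\in B}k_i=k}\Phi\bigl((v_i)_{i\in B}\bigr)\prod_{i\in B}e_i .
\]
Pulling back along diagonals shows that the symmetric function $\Phi$ is additive in each variable, and that it determines $\theta$ on all powers of $\Pro^1$. Thus $\Phi$ is a linear form on the degree $2k$ part of $\Sym(\pi_*W_j\otimes\Q)=H_*(W_j,\Q)$. The corresponding cohomology class has the same function $\Phi$, so it agrees with $\theta$ on powers of $\Pro^1$. The finite surjections $(\Pro^1)^m\to\Pro^m$ give the same conclusion for all products of projective spaces.
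\end{proof}

\subsection{Attaching tails}\label{sec.tails}
We abbreviate local complete intersection to lci. Let $\Ll_g^1$ be the stack of triples $(C,p,v)$, where $C$ is a reduced connected projective lci curve of arithmetic genus $g$ with $\omega_C$ ample, and $v$ is a nonzero tangent vector at a smooth point $p$. These curves are unobstructed, and $\omega_C^3$ is very ample by \cite[Theorem 1.1]{CFHR}. Thus $\Ll_g^1$ is a smooth quotient stack with open substack $\M_g^1$. In particular, every $\alpha\in A^*(\M_g^1)$ has an extension $\tilde\alpha\in A^*(\Ll_g^1)$.

A flat projective lci morphism $Z\to S$ to a smooth variety has a class $[Z/S]\in\Omega^*(S)$ which commutes with base change \cite[Chapters 6 and 7]{LM}. So $\xi(C)$ is defined for families in $\Ll_g^1$.

A \emph{tail} is a reduced connected projective lci curve $T$ with distinct smooth points $o,p'$ and a nonzero tangent vector at $p'$, such that $\omega_T(o)$ is ample. If $T$ has genus $h$, gluing $p$ to $o$ defines $\gamma_T\colon\Ll_g^1\to\Ll_{g+h}^1$. Two tails are \emph{linked} if they are joined by a chain of families over open subsets $U$ of affine spaces. Linked tails have the same $\gamma_T^*$, because $A^*(\Ll_g^1)\to A^*(\Ll_g^1\times U)$ is surjective.

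Choose a smooth tail $T_1$ of genus one and put $s(\alpha)=\gamma_{T_1}^*\tilde\alpha|_{\M_g^1}$. Smoothing the node by plumbing shows that $s$ is compatible with Harer's map in cohomology.

\begin{lemma}\label{lem.tails}
The map $s$ does not depend on $\tilde\alpha$ or $T_1$, and $s\rho_{g+1}=\rho_g$. If a tail $T$ of genus $h$ is linked to an irreducible rational nodal tail, then $s^h(\alpha)=\gamma_T^*\tilde\alpha|_{\M_g^1}$ for every extension $\tilde\alpha$ of $\alpha\in A^*(\M^1_{g+h})$.
\end{lemma}

\begin{proof}
On the open substack of curves which are smooth or have one node, two extensions differ by a class on the smooth boundary divisor. The normal bundle of this divisor pulls back to $T_pC\otimes T_oT_1$, which is trivial. The self-intersection formula gives independence of $\tilde\alpha$. All integral tails of genus one are linked through the cubics $y^2+a_1xy+a_3y=x^3+a_2x^2+a_4x$, which gives independence of $T_1$.

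If $C\to S$ and $T$ are smooth, then $C\cup T$ is a normal crossings divisor in $C\times T$ whose two components have trivial normal bundles. The formal group law gives $[C\cup T/S]=[C/S]+[T]-[\Pro^1]$, so
\begin{equation}\label{eq.xi}
\xi(C\cup T)=\xi(C).
\end{equation}
This proves $s\rho_{g+1}=\rho_g$.

The class $\gamma_{T_1}^*\tilde\alpha$ is itself an extension of $s(\alpha)$. Hence $s^h$ is computed by a chain of $h$ copies of $T_1$, which is linked to a chain of nodal cubics. This chain, like every irreducible rational nodal tail, comes from a point of $\overline\M_{0,2h+2}$ by gluing $h$ pairs of markings. Any two points of this smooth projective rational variety lie on a rational curve, and the choices of tangent vector are linked through $\G_m$.
\end{proof}

\section{Description of jet classes as cobordism operations}

Let $\F_d$ be the stack of finite flat lci schemes of degree $d$. It is smooth, because affine lci schemes are unobstructed. Fix $n$, and view $\Pro^n$ as the space of effective divisors $E\subset\Pro^1$ of degree $n$. Let $\J_d\to\Pro^n$ be the stack of pairs $(E,Z)$ with $Z\in\F_d(E)$. It is smooth over $\Pro^n$. Choosing a basis of $\Oo_Z$ presents it as the quotient of a smooth quasi-projective scheme by $\mathrm{GL}_{nd}$.

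A cover $Z\in\F_d(S\times\Pro^1)$ defines $j_Z\colon S\times\Pro^n\to\J_d$ by restriction to divisors. For $\beta\in A^{n+k}(\J_d)$ we define the \emph{jet class}
\[
\beta(Z)=\mathrm{pr}_{S*}\,j_Z^*\beta\in A^k(S).
\]
It commutes with pullback in the smooth variety $S$.

\begin{prop}\label{prop.jets}
For each $\beta$ there are maps $\mu\colon\Ot^0(S\times\Pro^1)\to A^k(S)$, natural in $S$, such that $\beta(Z)=\mu\bigl([Z/S\times\Pro^1]-d\bigr)$ for all $Z$.
\end{prop}

\subsection{Adding a sheet}
We first extend $\beta$ to covers of all larger degrees, by a variant of Dold's transfer argument for symmetric groups \cite{Dold}. Let $\overline E\to\T$ be a finite \'etale representable map of stacks of finite type, and let $r\geq0$ be a locally constant integer function on $\overline E$. Write $\T(r)\to\T$ for the stack of finite \'etale covers of $\overline E$ of degree $r$.

\begin{lemma}\label{lem.dold}
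The map $\iota\colon\T(r)\to\T(r+1)$ which adds a trivial sheet induces a surjective pullback on Chow groups.
\end{lemma}

\begin{proof}
Take a finite \'etale map $\T'\to\T$, a locally constant function $r'\geq0$ on $\overline E_{\T'}$ with constant fiberwise sum $|r'|$, and $b\in A_*(\T'(r'))$. Consider the stack over $\T'$ of covers of degree $r$ with a subcover of degree $r'$. It is flat over $\T'(r')$ and finite \'etale over $\T(r)$. Pulling back $b$ and pushing it forward gives a class $\tau_r(b)\in A_*(\T(r))$. Every class is of this form, with $\T'=\T$ and $r'=r$.

Compute $\iota^*\tau_{r+1}(b)$ by base change. The resulting stack decomposes according to the number of points of $\overline E$ over which the subcover contains the new sheet. The part with no such point contributes $\tau_r(b)$. The part with $i>0$ such points contributes a class $\tau_r(b_i)$. Here $\T'$ is replaced by its finite \'etale cover which chooses the $i$ points, and $r'$ is lowered by one at these points. By induction on $|r'|$, every $\tau_r(b)$ is in the image of $\iota^*$.
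\end{proof}

\begin{lemma}\label{lem.extend}
The \'etale map $\J_d\to\J_{d+1}$, $(E,Z)\mapsto(E,Z\sqcup E)$, induces a surjective pullback on Chow groups.
\end{lemma}

\begin{proof}
Stratify $\J_d$ by the multiplicities of $E$ and by the number $m$ of points at which $Z\to E$ is \'etale. On a stratum the support $\overline E$ of $E$ is finite \'etale over the base. The \'etale locus of $Z\to E$ has fibers of constant cardinality over the stratum, so it is finite and splits off from $Z$.

Let $\T$ be the reduced stack of the remaining data. These are a divisor $E$ with the given multiplicities and a nowhere \'etale finite flat lci scheme over $E$ of degree $d-r$, where $r\geq0$ is a function on $\overline E$ with sum $m$. \'Etale covers of $E$ and of $\overline E$ are equivalent. So the reduced stratum is $\T(r)$, and its image in $\J_{d+1}$ is $\T(r+1)$. These images stratify the open image of $\J_d$, and their preimages are the strata $\T(r)$. The result follows from Lemma~\ref{lem.dold} and the localization sequence.
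\end{proof}

\subsection{Proof of Proposition \ref{prop.jets}}
Let $\mathbf W$ be the rank zero summand of the motivic space $\Omega^\infty_{\Pro^1}\mathrm{MGL}$. Then $\pi_0\mathbf W(U)=\Ot^0(U)$ for smooth $U$ \cite{Lev}. Put $\F_\infty=\varinjlim\F_d$, and consider the Pontryagin--Thom map
\[
c\colon\F_\infty\to\mathbf W,\qquad Z\mapsto[Z/U]-d
\]
of \cite[Section 3]{EHKSY3}; see \cite{EHKSY2} for the comparison of transfers with Gysin maps. By \cite[Theorem 1.1]{BEHKSY}, the map $c$ is motivic localization followed by an acyclic map of Nisnevich sheaves, namely the plus construction.

Let $\mathcal E\cong\Pro^1\times\Pro^{n-1}$ be the universal divisor over $\Pro^n$. For a presheaf $\mathcal G$ on smooth schemes, define a presheaf on smooth $\Pro^n$-schemes by $J\mathcal G(U)=\mathcal G(U\times_{\Pro^n}\mathcal E)$. Then $J\F_d=\J_d$.

The functor $J$ commutes with filtered colimits and with the $\Aff^1$-singular construction. A finite scheme over a henselian local scheme is a finite disjoint union of henselian local schemes. So if $\mathcal G$ takes disjoint unions to products, the Nisnevich stalks of $J\mathcal G$ are finite products of stalks of $\mathcal G$. On such presheaves, $J$ therefore preserves motivic equivalences (compare \cite[Proposition 2.11]{BH}) and acyclic maps. An acyclic map becomes an equivalence after suspension. It follows that $Jc$ induces an isomorphism on motivic cohomology.

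We have $H^{2i,i}(\J_d)=A^i(\J_d)$, since $\J_d$ is a quotient by a general linear group and is thus motivically equivalent to its Borel construction \cite[Section 4.2]{MV}. By Lemma~\ref{lem.extend} and the Milnor exact sequence, $\beta$ extends to $J\F_\infty$. It therefore comes from a class $\hat\beta$ on $J\mathbf W$.

A class $\zeta\in\Ot^0(S\times\Pro^1)$ pulls back to $S\times\mathcal E$, and so defines a homotopy class $j_\zeta\colon S\times\Pro^n\to J\mathbf W$. The formula $\mu(\zeta)=\mathrm{pr}_{S*}\,j_\zeta^*\hat\beta$ has the required properties. \qed

\section{Proof of Theorem \ref{thm.generators}}

Fix $g\geq2$ and put
\[
d=2g+1,\qquad \delta=2g(g-1),\qquad n=3\delta,\qquad a=5\delta+1,\qquad G=g+(a-1)gd .
\]
Then $G\leq20g^4$. By Lemma~\ref{lem.tails}, it suffices to show that $s^{G-g}\alpha\in\rho_g(R^k)$ for all $\alpha\in A^k(\M_G^1)$.

We construct a space $\Y$ of covers of $\Pro^1$ on which every Chow class is a jet class. We then deform the universal curve of genus $g$, with a tail attached, into $\Y$.

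\subsection{A space of covers with plane models}
Let $\Aa$ be a locally free algebra of rank $d$ over a ring $P$, and let $y\in\Aa$ have characteristic polynomial $F$. Suppose that the determinant ideal of $(1,y,\ldots,y^{d-1})\colon P^d\to\Aa$ is generated by a nonzerodivisor $q$. Then $P^d\subset\Aa\subset q^{-1}P^d$.

\begin{lemma}\label{lem.change}
Let $F'$ be monic of degree $d$, with $F'\equiv F\bmod q^2h$ for some $h\in P$. The same lattice $\Aa$ is a subalgebra $\Aa'$ of $P[q^{-1}][Y]/(F')$, and $\Aa'/h=\Aa/h$ as algebras. If $\Aa$ is lci over $P$ and $q$ divides $h$, then $\Aa'$ is lci over $P$.
\end{lemma}

\begin{proof}
The two products of a pair of elements of $P^d$ differ by an element of $q^2hP^d$. So the two products of a pair of elements of $\Aa$ differ by an element of $hP^d\subset h\Aa$. If $q$ divides $h$, the fibers of $\Aa'$ over $q=0$ are those of $\Aa$, and the other fibers are generated by $y$.
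\end{proof}

Let $\Y$ parametrize the following pairs $(\Aa,y)$. Here $\Aa$ is a finite flat lci algebra of rank $d$ on $\Pro^1$ and $y\in H^0(\Aa(a))$. We require that the determinant of
\[
(1,y,\ldots,y^{d-1})\colon\ \Lambda=\textstyle\bigoplus_{i=0}^{d-1}\Oo(-ia)\longrightarrow\Aa
\]
vanish along a relative effective divisor $D$ of degree $\delta$ disjoint from $\infty$. Write $q(x)$ for the monic equation of $D$.

A pair is determined by the lattice $\Aa\supset\Lambda$, which is a point of a Quot scheme, and by the characteristic polynomial
\[
F=Y^d+f_1(x)Y^{d-1}+\cdots+f_d(x),\qquad\deg f_i\leq ia .
\]
Being a subalgebra is a closed condition and being lci is an open one. Thus $\Y$ is a quasi-projective scheme. Let $Z\in\F_d(\Y\times\Pro^1)$ be the universal cover.

By Lemma~\ref{lem.change} we may add multiples of $q^3$ to the $f_i$, within the degree bounds. Division with remainder gives
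\begin{equation}\label{eq.product}
\Y\cong\Y_0\times\Aff^N,
\end{equation}
where $\Y_0$ is the locus on which all $\deg f_i<3\delta$.

\begin{prop}\label{prop.Y}
The scheme $\Y$ is smooth, and every class in $A^*(\Y)$ is a jet class $\beta(Z)$.
\end{prop}

\begin{proof}
Let $\J_d'\to\J_d$ be the vector bundle of sections $y\in H^0(\Oo_Z(a))$. We first show that the restriction map $\ev\colon\Y\times\Pro^n\to\J_d'$ is smooth. This implies that $\Y$ is smooth.

Let $B'\to B$ be a small extension of Artin local $\C$-algebras. Take $(\Aa,y)\in\Y(B)$, a divisor $E'\in\Pro^n(B')$, and a pair on $E'$ lifting the restriction of $(\Aa,y)$. Choose an affine line $U\subset\Pro^1$ containing the supports of $D$ and $E'$. The two pairs glue on the closed subscheme $U_B\cup E'$ of $U_{B'}$, which has square-zero ideal. Since $\F_d$ is smooth, they extend to a pair $(\Aa',y')$ on $U_{B'}$. Let $D'$ be its determinant divisor and $F'$ its characteristic polynomial.

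The divisor $2D'+E'$ has degree $5\delta\leq a$, so every section of $\Oo(ia)$ on it extends to $\Pro^1$. Hence $F$ has a lift $F''$, with coefficients in $H^0(\Pro^1_{B'},\Oo(ia))$, which agrees with $F'$ on $2D'+E'$. Replace $F'$ by $F''$ using Lemma~\ref{lem.change}. This changes neither the reduction to $B$ nor the restriction to $E'$. Away from $D'$ the new algebra is defined by $F''$ alone, so it extends to $\Pro^1_{B'}$. This is the required lift.

By \eqref{eq.product}, the group $A^*(\Y)$ is spanned by the classes of subvarieties $V=V_0\times\Aff^N$. Let $\Gamma\subset\Y\times\Pro^n$ be the graph over $V$ of the map $(\Aa,y)\mapsto3D$. We claim that the closed subset $\Gamma$ is a union of fibers of $\ev$.

Suppose that $(\Aa,y)\in V$ and $(\Aa_1,y_1)\in\Y$ have isomorphic restrictions to $3D$. Then $D_1\cap3D=D$, and comparing degrees gives $D_1=D$. The kernel of $\Lambda\to\Aa|_D$ is $\Aa(-D)$, so the two lattices coincide. Finally, $F_1\equiv F\bmod q^3$. The two pairs thus have the same image in $\Y_0$, which proves the claim.

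Since $\ev$ is open, $\ev(\Gamma)$ is closed in the image of $\ev$. Let $\overline V$ be its reduced closure in $\J_d'$. Since $\ev$ is smooth, $\ev^*[\overline V]=[\Gamma]$. The class $[\overline V]$ is the pullback of some $\beta\in A^*(\J_d)$, and $\beta(Z)=\mathrm{pr}_*[\Gamma]=[V]$.
\end{proof}

Let $\Y^1\subset\Y$ be the locus where all $\deg f_i<ia$ and the coefficient of $x^{ad-1}$ in $f_d$ is $-1$. It is the product of $\Y_0$ with an affine subspace of $\Aff^N$. So it is smooth, and $A^*(\Y)=A^*(\Y^1)$.

Put $u=1/x$ and $w=y/x^a$. Near $\infty$, a cover in $\Y^1$ has equation $w^d=u\,\epsilon(u,w)$ with $\epsilon(0,0)=1$. It has a single point over $\infty$, which is smooth with local parameter $w$. The curve is therefore integral, and its genus is $1-\chi(\Lambda)-\delta=G$. Marking this point with the vector $\partial/\partial w$ gives a morphism $\Y^1\to\Ll_G^1$.

\subsection{Deforming the universal curve into $\Y^1$}
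Put $e=d-1$ and $e'=ad-1$. For $(C,p,v)\in\M_g^1$, let $t$ be a local parameter at $p$ with $dt(v)=1$. Let $S\to\M_g^1$ parametrize the pairs of functions $x,y$ on $C\setminus p$ with leading terms $t^{-d}$ and $t^{-e}$. Since $d,e\geq2g$, this is an affine bundle, and $A^*(S)=A^*(\M_g^1)$. We denote the universal curve over $S$ by $C$.

\begin{prop}\label{prop.deform}
There is a morphism $S\times\Aff^1\to\Ll_G^1$ which factors through $\Y^1$ on $S\times1$ and classifies $C\cup T$ on $S\times0$. Here $T$ is a fixed smooth tail which is linked to an irreducible rational nodal tail.
\end{prop}

\begin{proof}
The function $x$ makes $C$ a finite flat lci cover of $S\times\Pro^1$ of degree $d$. The pole orders show that the characteristic polynomial $F(x,Y)$ of $y$ has its exponents in the triangle $\Delta$ with vertices $(0,0),(e,0),(0,d)$. Its terms on the slanted edge are $Y^d-x^e$.

The local parameter $y/x$ generates $x_*\Oo_C$ near $\infty$. So the determinant of $\bigoplus_{i<d}\Oo(-i)\to x_*\Oo_C$ vanishes along a monic polynomial $q\in\Oo_S[x]$, of degree $\binom{d-1}{2}-g=\delta$. For $\sigma\in\Aff^1$, put
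\[
F_\sigma=F-\sigma^{d(e'-e)}\,x^{e'-3\delta}q^3 .
\]
Lemma~\ref{lem.change} turns $\Oo(C\setminus p)$ into a family of lci algebras $\Aa_\sigma$ over $\Oo_S[x]$. At $\sigma=1$ it defines a morphism $S\to\Y^1$.

We compactify this family in a standard toric degeneration. Let $\Delta'$ be the triangle with vertices $(e,0),(e',0),(0,d)$. The convex function $\nu(i,j)=\max(0,di+ej-de)$ on $\Delta\cup\Delta'$ defines a flat projective family $\mathcal X\to\Aff^1_\sigma$. Its general fiber is the toric surface $X_{\Delta\cup\Delta'}$ and its special fiber is $X_\Delta\cup X_{\Delta'}$. The monomials $\sigma^rx^iY^j$ with $(i,j)\in\Delta\cup\Delta'$ and $r\geq\nu(i,j)$ are sections of its polarization.

Thus $F_\sigma$ is such a section. It restricts to $F$ on $X_\Delta$ and to $Y^d-x^e-x^{e'}$ on $X_{\Delta'}$. Its zero locus $\mathcal C\subset S\times\mathcal X$ is flat and projective over $S\times\Aff^1$. It avoids the fixed points belonging to $(e,0)$, $(e',0)$ and $(0,d)$.

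Both edges of $\Delta'$ through $(0,d)$ are primitive, so $\mathcal C$ meets the toric stratum of each in one reduced point per fiber. Along the stratum of the common edge of $\Delta$ and $\Delta'$, the family $\mathcal X$ is $\{z_1z_2=\sigma\}\times\G_m$. The corresponding point is therefore a node of the special fiber. The other edge gives a section in the smooth locus. The monomial $\sigma^{e-ad}Y/x^a$ is a relative local parameter along it, and supplies the tangent vector.

In the chart $\Aff^2\times\Aff^1$ at the vertex $(0,0)$, replace $\mathcal C$ by $\Spec\Aa_\sigma$. This finite modification is an isomorphism away from the locus $q=0$, which is finite over $S\times\Aff^1$. It therefore glues with the rest of $\mathcal C$. The resulting family has integral lci fibers for $\sigma\neq0$. Its fiber at $\sigma=0$ is $C\cup T$, where $T\subset X_{\Delta'}$ is the smooth curve $Y^d=x^e+x^{e'}$. This is the required morphism.

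It remains to link $T$ to a rational nodal tail. The polynomials with Newton polygon $\Delta'$ form an open subset of an affine space. They are all irreducible, since a triangle with a primitive edge is not a nontrivial Minkowski sum. So they define a family of integral tails containing $T$. The family also contains the closures of the rational curves
\[
\tau\longmapsto\Bigl(\tau^d,\ \sum_{i=e}^{e'}b_i\tau^i\Bigr),\qquad b_eb_{e'}\neq0 .
\]
Over $x\neq0,\infty$, such a curve is locally a union of $d$ graphs. At a given $\tau$, the tangency of two graphs imposes two independent linear conditions on the $b_i$, as one sees from $b_e$ and $b_{e'}$. The concurrence of three graphs also imposes two, as one sees from $b_e,b_{e+1},b_{e+2}$. Hence the general such curve is nodal.
\end{proof}

\subsection{End of the proof}
Extend $\alpha$ to $\tilde\alpha\in A^k(\Ll_G^1)$, and let $Z_S\to S\times\Pro^1$ be the cover at $\sigma=1$. By Lemma~\ref{lem.tails}, Proposition~\ref{prop.deform} and homotopy invariance, $s^{G-g}\alpha$ is the pullback of $\tilde\alpha$ along $S\to\Y^1\to\Ll_G^1$. By Propositions~\ref{prop.Y} and~\ref{prop.jets} it equals $\mu(\zeta)$ for some natural transformation $\mu$, where $\zeta=[Z_S/S\times\Pro^1]-d$.

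The fiber of $Z_S$ over $\infty$ is constant, so $\zeta$ vanishes on $S\times\infty$. Thus $\zeta=z\cdot\mathrm{pr}_{S*}\zeta$, where $z=c_1(\Oo(1))$. Homotopy invariance and \eqref{eq.xi} give $\xi(Z_S)=\xi(C)$, so
\[
\zeta=z\cdot\bigl(\xi(C)+(1-G-d)[\Pro^1]\bigr).
\]
The formula $\theta(\eta)=\mu\bigl(z\cdot(\eta+(1-G-d)[\Pro^1])\bigr)$ defines an element of $\Theta_{-1}^k$, and $s^{G-g}\alpha=\rho_g(\theta)$. \qed

\section{Computing the relations}

Let $MT(r)$ be the Thom spectrum of the negative of the tautological bundle on $BU(r)$. Direct sum gives products $MT(r)\wedge MT(r')\to MT(r+r')$. The zero sections give maps $\varepsilon\colon MT(r)\to\Sigma^\infty BU(r)_+$, which respect products and are surjective in homology. The spectra $M_r=\Sigma^{2r-2}MT(r)$ filter $\Sigma^{-2}MU$, and $\varepsilon$ identifies $M_r/M_{r-1}$ with $\Sigma^{2r-2}BU(r)_+$. Put
\[
N=\Sigma^{-2}MU/M_1,\qquad N'=\bigvee_{\omega_1\geq2}\Sigma^{2|\omega|-2}MU .
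\]
The operations $t_\omega$ with $\omega_1\geq2$ vanish on $M_1$, and their reductions form a basis of $H^*(N,\Z)$. So they define a map $N\to N'$ which is split injective in homology. We obtain infinite loop maps with null composite
\begin{equation}\label{eq.spaces}
X=\Omega^\infty_0MT(1)\longrightarrow W=W_{-1}\longrightarrow W'=\prod_{\omega_1\geq2}W_{|\omega|-1}.
\end{equation}

By \cite{MW,Har}, the Pontryagin--Thom map $\M_g^1\to X$, translated to the base component, is an isomorphism on integral homology in a range which tends to infinity with $g$. In the limit, $B\Gamma_\infty\to X$ is a homology equivalence. The composite $\M_g^1\to W$ classifies the realization of $\xi(C)$.

\subsection{Morava $K$-theory of spectra with even cells}
Fix a prime $\ell$, and let $K$ be a Morava $K$-theory of positive height at $\ell$. For an infinite loop map $B_1\to B_2$ we use the bar spectral sequence
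\[
\Tor^{K_*B_1}(K_*B_2,K_*)\Longrightarrow K_*(B_2/\!/B_1),
\]
which respects products and coproducts. For $\ell=2$, the failure of commutativity of $K$ is given by a Bockstein derivation of odd degree. It vanishes on homology concentrated in even degrees, and on algebras generated by suspensions of such homology. These are the only algebras we compute with.

Call an augmented commutative $K_*$-algebra $H$ \emph{regular} if it is concentrated in even degrees and $\Tor^H(K_*,K_*)$ is the exterior algebra on $\Tor_1$, the module of indecomposables. Polynomial and Laurent polynomial algebras on even generators are regular, as are their tensor products. Two examples are $K_*\Omega^\infty\Sigma^{-4}MU$ \cite{Wil,RW} and $K_*QS^{2m}$ for $m\geq0$ (see \cite{Kas2} and \cite[Section 5]{Str}). Here $Q=\Omega^\infty\Sigma^\infty$.

Suppose that $K_*\Omega^\infty L$ is regular and $\pi_{-1}L=0$. Let $V(L)$ be the suspension of its module of indecomposables. The bar spectral sequence is generated in filtration one, so it collapses and gives
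\begin{equation}\label{eq.exterior}
K_*\Omega^\infty\Sigma L=\textstyle\bigwedge V(L).
\end{equation}
The generators are odd and primitive. Their squares vanish because there are no even primitives.

We say that a spectrum of finite type is \emph{even} if it has cells only in even dimensions $\geq0$.

\begin{lemma}\label{lem.exact}
If $L$ is even, then $K_*\Omega^\infty L$ is regular. The functor $V$ takes cofiber sequences of even spectra to short exact sequences.
\end{lemma}

\begin{proof}
Suppose that $L_2=L_1\cup e^{2m}$, where $L_1$ is even and $H_1=K_*\Omega^\infty L_1$ is regular. Put $H_2=K_*\Omega^\infty L_2$ and $H_3=K_*QS^{2m}$. If $m=0$, then $H_2=H_1\otimes H_3$.

If $m>0$, then $K_*QS^{2m-1}$ is exterior on odd generators by \eqref{eq.exterior}, so it maps trivially to $H_1$. The bar spectral sequence for $H_2$ is then the tensor product of $H_1$ with the one for $H_3$. It is concentrated in even degrees and collapses. So $H_2$ is even and free over $H_1$, and $H_2\otimes_{H_1}K_*=H_3$.

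The change of rings spectral sequence $\Tor^{H_3}\otimes\Tor^{H_1}\Rightarrow\Tor^{H_2}$ is generated as an algebra in total degree one, so it also collapses. Thus $H_2$ is regular, and $0\to V(L_1)\to V(L_2)\to V(S^{2m})\to0$ is exact. The lemma follows by attaching cells one at a time, applying the snake lemma, and passing to the colimit.
\end{proof}

\begin{lemma}\label{lem.snaith}
Let $B\to B'$ be a map of connected pointed spaces of finite type whose reduced integral homology is free and concentrated in odd degrees. If it is surjective on $K_*$, then so is $QB\to QB'$.
\end{lemma}

\begin{proof}
Let $\mathbf E$ be the corresponding Morava $E$-theory, which is an $E_\infty$-ring. The homotopy groups of $L_K(\mathbf E\wedge B)$ and $L_K(\mathbf E\wedge B')$ are completions of free modules. The map between them is surjective modulo the maximal ideal, hence surjective. So it has a section as a map of $K$-local $\mathbf E$-modules.

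For each extended power $D_m$, the module $L_K(\mathbf E\wedge D_mB)$ is a functor of $L_K(\mathbf E\wedge B)$. Hence $K_*\mathbf E\otimes K_*D_mB\to K_*\mathbf E\otimes K_*D_mB'$ is surjective, and so is $K_*D_mB\to K_*D_mB'$. The result follows from the Snaith splitting $\Sigma^\infty QB\simeq\bigvee_{m\geq1}D_mB$, which is natural for maps of spaces.
\end{proof}

\subsection{Brown--Peterson cohomology of $X$}
Lemma~\ref{lem.exact} does not apply to $\Sigma^{-4}MU$, which has negative cells. We get around this with Adams operations, following an idea of Madsen and Tillmann \cite{MT}.

\begin{prop}\label{prop.onto}
The map $V(\Sigma^{-4}MU)\to V(\Sigma^{-2}N)$ is surjective.
\end{prop}

\begin{proof}
By Lemma~\ref{lem.exact}, the target is filtered with quotients $V(\Sigma^{2r-4}BU(r)_+)$ for $r\geq2$. By \eqref{eq.exterior}, it suffices to prove that
\begin{equation}\label{eq.layer}
\varepsilon_*\colon K_*\Omega^\infty_0\Sigma^{2r-3}MT(r)\longrightarrow K_*Q\bigl(\Sigma^{2r-3}BU(r)_+\bigr)
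\end{equation}
is surjective for $r\geq2$. We may localize at $\ell$. We will use two auxiliary maps.

The virtual surface $[\Pro^1\times\Pro^1]-[\Pro^2]$ has Euler characteristic one. It defines $\chi\colon S^0\to MT(2)$ such that $\varepsilon\chi$ is the inclusion of a point.

Next, put $u=\ell+1$. Let $\psi^u\colon\CP\to\CP$ classify the $u$-th power of the tautological bundle $H$. There are two maps $f,f'$ from the Thom spectrum of $-H^u$ to $MT(1)$. The map $f$ is fiberwise dual to the power map $H\to H^u$. It has degree $u$ on the fibers, so it is an $\ell$-local equivalence, and $\varepsilon f=\varepsilon$. The map $f'$ is induced by $\psi^u$, and $\varepsilon f'=\psi^u\varepsilon$.

The self-map $1-uf'f^{-1}$ vanishes on the bottom cell $S^{-2}$, whose cofiber is $\varepsilon$. So it equals $\tau\varepsilon$ for some $\tau\colon\Sigma^\infty\CP_+\to MT(1)$. The difference $\varepsilon\tau-(1-u\psi^u)$ factors through $S^{-1}$ and is therefore null. Thus $\varepsilon\tau=1-u\psi^u$.

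The map $1-u\psi^u$ is injective on $\widetilde K^*(\CP)=xK^*[[x]]$. To see this, set the periodicity generator equal to $1$. A nonzero series $\phi$ in the kernel is fixed by $x\mapsto[u](x)$. Since $\mathbb F_\ell((x))$ is finite over $\mathbb F_\ell((\phi))$, the automorphism $[u]$ would have finite order. This is impossible for a formal group of finite height. By duality, $1-u\psi^u$ is surjective on $\widetilde K_*(\CP)$.

Now define a spectrum $L$ and a space $B$ by
\begin{align*}
L&=\Sigma^{2r-4}\bigl((\CP\wedge MT(r-1))\vee MT(r-2)\bigr),\\
B&=\Sigma^{2r-3}\bigl((\CP\wedge BU(r-1)_+)\vee BU(r-2)_+\bigr).
\end{align*}
Multiplication by $\tau$ and $\chi$ gives $\Sigma L\to\Sigma^{2r-3}MT(r)$. Its composite with $\varepsilon$ factors as
\[
\Sigma L\xrightarrow{\ \varepsilon\ }\Sigma^\infty B\longrightarrow\Sigma^{2r-3}BU(r)_+ .
\]
The spectrum $L$ is even, and the first arrow is surjective in homology. By Lemma~\ref{lem.exact} it is surjective on $K_*\Omega^\infty$.

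The second arrow comes from a map of spaces. Indeed $2r-3\geq1$, and one suspension suffices to define both $1-u\psi^u$ and the splitting of $\CP_+\to\CP$. The group $K_*BU(r)$ has as a basis the monomials of degree $r$ in the standard basis $b_0,b_1,\ldots$ of $K_*\CP$. The first summand of $B$ gives all monomials divisible by some $b_i$ with $i>0$, and the second gives $b_0^r$. By Lemma~\ref{lem.snaith}, the second arrow is also surjective on $K_*\Omega^\infty$. Hence \eqref{eq.layer} is surjective.
\end{proof}

Let $BP_\ell$ be $\ell$-complete Brown--Peterson cohomology, with the skeleton topology. We use the following theorem of Ravenel, Wilson and Yagita \cite[Theorem 1.19]{RWY}. Let $X_1\to X_2\to X_3$ be maps of $H$-spaces of finite type with null composite. Suppose that for every $K$ the three Hopf algebras $K_*X_i$ are even and bicommutative, and that $K_*X_1$ is the Hopf kernel of $K_*X_2\to K_*X_3$. Then $BP_\ell^*X_1$ is the quotient of $BP_\ell^*X_2$ by the closed ideal generated by $\widetilde{BP}{}_\ell^*X_3$.

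\begin{prop}\label{prop.BP}
The map $BP_\ell^*W\to BP_\ell^*X$ is surjective and induces an isomorphism
\[
R^*\otimes\Z_\ell\cong BP_\ell^{2*}X\big/\overline{(v_1,v_2,\ldots)} .
\]
\end{prop}

\begin{proof}
Put $V=V(\Sigma^{-4}MU)$, $V'=V(\Sigma^{-2}N)$ and $V''=V(\Sigma^{-2}N')$. The map $V\to V'$ is surjective by Proposition~\ref{prop.onto}, and $V'\to V''$ is injective by Lemma~\ref{lem.exact}. Let $V_0$ be the kernel of $V\to V'$.

The space $X$ is the homotopy quotient of $\Omega^\infty\Sigma^{-1}N$ by $\Omega W$. By \eqref{eq.exterior}, its bar spectral sequence has $E^2=\Tor^{\bigwedge V}(\bigwedge V',K_*)$. This is the divided power algebra $\Gamma(V_0)$ on the suspension of $V_0$. The maps \eqref{eq.spaces} induce on $E^2$-terms the maps
\[
\Gamma(V_0)\longrightarrow\Gamma(V)\longrightarrow\Gamma(V'').
\]
All three terms are even, so the spectral sequences collapse. In particular, $K_*X$ injects into $K_*W$.

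An element of the Hopf kernel of $K_*W\to K_*W'$ has its leading term in the Hopf kernel of $\Gamma(V)\to\Gamma(V'')$, which is $\Gamma(V_0)$. Subtracting an element of $K_*X$ lowers its filtration. By induction the Hopf kernel is $K_*X$, and the theorem above applies to \eqref{eq.spaces}.

Since $W$ has torsion-free cohomology, the quotient of $BP_\ell^*W$ by $\overline{(v_1,v_2,\ldots)}$ is $H^*(W,\Z_\ell)$. The same holds for $W'$. By Proposition~\ref{prop.operations} and the K\"unneth formula, $H^{>0}(W',\Z)$ generates exactly the ideal $I$ of \eqref{eq.R}.
\end{proof}

\subsection{Proof of Theorem \ref{thm.main}}
Let $k>0$, and suppose that $\theta\in\Theta_{-1}^k$ satisfies $\rho_g(\theta)=0$ for all $g$. Lift $\theta$ to $\hat\theta\in MU^{2k}(W)$. The algebraic cobordism class $\hat\theta(\xi(C))$ maps to zero in $A^k(\M_g^1)$, so it lies in $\Laz_{>0}\cdot\Omega^*(\M_g^1)$. By Proposition~\ref{prop.operations}, the pullback of $\hat\theta$ to $BP_\ell^*(\M_g^1)$ lies in the ideal $(v_1,v_2,\ldots)$.

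Exhaust $X$ by finite skeleta $X^{(m)}$. By the Madsen--Weiss theorem, each inclusion $X^{(m)}\to X$ factors stably through some $\M_g^1$. So the equation $\hat\theta=\sum_iv_iz_i$ has a solution in $BP_\ell^*X^{(m)}$. These groups are finitely generated over $\Z_\ell$ in each degree, so the sets of solutions are compact. Their inverse limit is therefore nonempty, and $\hat\theta|_X\in\overline{(v_1,v_2,\ldots)}$. By Proposition~\ref{prop.BP}, the class $\theta$ vanishes in $R^k\otimes\Z_\ell$ for every $\ell$. Since $R^k$ is finitely generated, $\theta$ vanishes in $R^k$.

Thus the kernels of the $\rho_g$ on $R^k$ form a decreasing sequence with zero intersection. The ideal $I$ contains $m_\omega=m_\emptyset\circ t_\omega$ whenever $\omega_1\geq2$. So $R^*\otimes\Q$ is generated by the classes $\kappa_i=(-1)^{i+1}m_{(1^{i+1})}$. These are algebraically independent in stable cohomology, so the kernels are finite for $g\geq3k+1$. They therefore vanish for large $g$.

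By Theorem~\ref{thm.generators}, each component of an element of $\varprojlim A^k(\M_g^1)$ lies in $\rho_g(R^k)$. For large $g$ its preimage in $R^k$ is unique, and hence independent of $g$. \qed

\subsection{Proof of Theorem \ref{thm.Mg}}
Let $h\geq3k+1$ and $g\geq20h^4$. Consider the composite
\[
\pi\colon A^k(\M_g)\longrightarrow A^k(\M_g^1)\xrightarrow{\ s^{g-h}\ }A^k(\M_h^1).
\]
Its image is $\rho_h(R^k)$ by Theorem~\ref{thm.generators}, and the corresponding map on $H^{2k}$ is an isomorphism. Taking $h=3k+1$ shows that $A^k(\M_g)$ and $R^k$ have the same image in cohomology.

This is also the image of $H^{2k}(W,\Z)$ in $H^{2k}(X,\Z)$, so its elements lift to $MU^{2k}(X)=MU^{2k}(B\Gamma_\infty)$. Conversely, a class which lifts lies in the image of $H^{2k}(W,\Z_\ell)$ for every $\ell$, by Proposition~\ref{prop.BP}. It therefore lies in the image of $H^{2k}(W,\Z)$.

For the second statement, take $h$ so large that $\rho_h$ is injective on $R^k$. Then $\rho_h^{-1}\pi$ is a retraction onto $R^k$, and its kernel is homologically trivial. \qed

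\section{Proof of Theorem \ref{thm.low}}

\subsection{Large primes}
Let $\ell>k+2$ be prime. In complex dimension at most $k+1<\ell-1$, there are no congruences among Chern numbers at $\ell$. Evaluate the function $\Phi$ from the proof of Proposition~\ref{prop.operations} on the $\ell$-local basis dual to the Chern numbers. Its values are the coefficients of $\theta$ as a polynomial in the $m_\omega$, multiplied by divisors of $k!$. So $\Theta_{-1}^k\otimes\Z_{(\ell)}$ is spanned by monomials in the $m_\omega$. Hence $R^k\otimes\Z_{(\ell)}$ is spanned by the monomials in the $\kappa_i$, which are independent.

\subsection{Codimension one and two}
The map $\Omega^{-1}\to K_0$ sends $[C/S]$ to $1-\mathbb E^\vee$, where $\mathbb E$ is the Hodge bundle. Thus $\lambda_i=c_i(\mathbb E)$ is defined by an element of $\Theta_{-1}^i$. Grothendieck--Riemann--Roch gives
\[
\lambda_1=\frac{m_{11}+m_2}{12},\qquad\lambda_2=\frac{m_{21}}{24}+\frac{\lambda_1^2}{2}.
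\]
The Todd genus and $c_2$ identify $\Laz_2$ with $\Z^2$. The numbers $(c_1^3,c_1c_2,c_3)$ identify $\Laz_3$ with $2\Z\oplus24\Z\oplus2\Z$ \cite{Hir}. In particular, $\Theta_{-1}^1$ has basis $\lambda_1,m_2$. We have $\Theta_j^k=0$ for $0<k<j$, and $\Theta_j^j=\Z m_\emptyset$ for $j>0$. So $I^1=\Z m_2$ and $R^1=\Z\lambda_1$.

In degree two it is enough to test integrality on $\Pro^2$ and $\Pro^1\times\Pro^1$. An element of $\Ot^{-1}(\Pro^2)$ is $vz+wz^2$, with $v\in\Laz_2$, $w\in\Laz_3$ and $z=c_1(\Oo(1))$. Let $i$ be the Todd genus of $v$ and let $j=c_2(v)$. Then $\lambda_1$ and $m_2$ have degrees $i$ and $j$, and
\[
m_{111}=3j-36i+c_1^3(w),\qquad m_{21}=-12i+c_1c_2(w),\qquad m_3=-j+c_3(w).
\]
On $\Pro^1\times\Pro^1$, the class $m_2^2$ is even, and these three operations are the Chern numbers of an element of $\Laz_3$. So
\[
u_1=\frac{m_{111}+m_2^2}{2},\qquad u_2=\frac{m_3+m_2^2}{2}
\]
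are integral. By subtracting an integral combination of $u_1,\lambda_2,u_2$, any element of $\Theta_{-1}^2$ reduces to a quadratic form in $\lambda_1,m_2$. This form is integer-valued on $\Z^2$, so it has integer coefficients. Hence $\Theta_{-1}^2$ has basis $\lambda_1^2,\ \lambda_1m_2,\ m_2^2,\ \lambda_2,\ u_1,\ u_2$.

Testing on $iz+j[\Pro^1]z^2$ shows in the same way that $\Theta_1^2$ has basis $m_\emptyset^2$ and $(m_1+m_\emptyset^2)/2$. The operation $t_1$ is a derivation which sends each Chern root $x$ to $-x^2$. So $t_1c_2=3c_3-c_1c_2$. Together with $t_1f_*y=f_*(c_1(T_f)y+t_1y)$, this gives $m_1\circ t_2=3m_3$. Therefore $I^2$ is spanned by $\lambda_1m_2$, $m_2^2$ and
\[
\frac{3m_3+m_2^2}{2}=3u_2-m_2^2,\qquad m_3=2u_2-m_2^2,\qquad m_{21}=24\lambda_2-12\lambda_1^2 .
\]
These relations kill $u_2$ and leave the stated presentation, with $\kappa_2/2=-u_1$. \qed

\begin{remark}
The relation $12\lambda_1^2=24\lambda_2$ holds on every $\M_g$. For $g=2$, where $10\lambda_1=0$, it is exactly the quadratic relation in Theorem~\ref{thm.known}.

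On $\Hh_{g,w}$, the Hodge bundle has Chern roots $\psi,3\psi,\ldots,(2g-1)\psi$. Thus
\[
\lambda_1^2-2\lambda_2=\frac{g(2g-1)(2g+1)}{3}\,\psi^2 .
\]
By the theorem of Edidin and Hu, this class is killed by $12$, and it has order exactly $12$ when $g\not\equiv2\bmod3$. The torsion of $R^2$ also agrees with Ebert's calculation $H_3(B\Gamma_\infty,\Z)=\Z/12$ \cite{Ebe}.
\end{remark}

\end{document}
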